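\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\newcommand{\CONGEST}{\textsf{CONGEST}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sel}{\mathrm{Select}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\poly}{poly}

\title{Distributed Graph Coloring Below the Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic \CONGEST{} algorithm that computes an $O(k\Delta)$-coloring in $O((\Delta/k)^{0.293}+\log^* n)$ rounds for every $1\le k\le\Delta$, and a $(\Delta+1)$-coloring in $O(\Delta^{0.293}+\log^* n)$ rounds. The best previous exponent was $1/2$ in both cases, even in the \LOCAL{} model. With more colors the gain grows: $O(\Delta^{2-\alpha})$ colors take $O(\Delta^{0.293\alpha^2}+\log^* n)$ rounds instead of $O(\Delta^{\alpha/2}+\log^* n)$. Nodes choose their colors digit by digit and use a different schedule for each digit. We also obtain faster algorithms for ruling sets. Finally, we prove that $(\Delta+1)$-coloring needs $\Omega(\log\Delta/\log\log\Delta)$ deterministic \LOCAL{} rounds, so it cannot be solved in $O(\log^* n)$ rounds on general graphs.
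\end{abstract}

\section{Introduction}

A \emph{$c$-coloring} of an $n$-node graph of maximum degree $\Delta$ gives each node one of $c$ colors so that the endpoints of every edge differ. Linial \cite{Lin92} showed that a network can compute an $O(\Delta^2)$-coloring of itself in $O(\log^* n)$ rounds, and that $\Omega(\log^* n)$ rounds are needed already on cycles. It is therefore natural to ask for the smallest $f$ such that a given number of colors can be reached in $f(\Delta)+O(\log^* n)$ rounds. This is the \emph{truly local complexity} of the problem.

Maus \cite{Mau21} gave a simple algorithm that computes $O(k\Delta)$ colors with $f=O(\Delta/k)$, and a refinement with $f=O(\sqrt{\Delta/k})$. For $\Delta+1$ colors the record is $f=O(\sqrt\Delta)$, due to Fuchs and Kuhn \cite{FK26b}, who name $f=o(\sqrt\Delta)$ as one of the main open questions of the area. In the other direction, no lower bound beyond Linial's was known for $(\Delta+1)$-coloring.

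We make progress on both sides. First, we lower the exponent $1/2$ to any constant above $1-1/\sqrt2\approx0.2929$, for the whole trade-off and for $\Delta+1$ colors. Earlier sublinear algorithms compute one schedule and let each node pick its whole color in its time slot. In our algorithm a color is a string of digits. Each node has a priority, also a string of digits, and each color digit is scheduled by only a few priority digits. The schedules are therefore short, and together they still favor the same endpoint of every edge. The priority digits are chosen in the same way.

Second, we show that the exponent decays quadratically as the number of colors approaches $\Delta^2$. This also yields faster algorithms for ruling sets.

Third, we prove a lower bound on the number of colors that any $T$-round algorithm must use. It gives $f=\Omega(\log\Delta/\log\log\Delta)$ for $(\Delta+1)$-coloring. Our bounds do not meet, and whether $f$ can be polylogarithmic remains open.

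\subsection{Our Contributions}

\paragraph{The \LOCAL{} and \CONGEST{} models.}
Nodes have unique $O(\log n)$-bit IDs and know $\Delta$ and the other global parameters. In each synchronous round a node may send a message to each neighbor. Messages are unbounded in \LOCAL{} and have $O(\log n)$ bits in \CONGEST. Local computation is free. We write $[a]=\{1,\dots,a\}$.

\medskip
Call a triple $(t,J,K)$ of positive integers \emph{admissible} if
\[
2t\le J\le K/2\qquad\text{and}\qquad J(J+1)\le 2t(K-t).
\]
A \emph{base} is a number $B=2^b$ where $b$ is a positive multiple of $2^K$. All our algorithms come from the following theorem.

\begin{theorem}\label{thm:main}
For every admissible $(t,J,K)$ there are a constant $C_0$ and a deterministic algorithm with the following behavior for every base $B$.
\begin{description}
\item[Input:] A graph with a proper $m$-coloring, where $m\le B^{2K}$, and at each node $v$ a list $L_v\subseteq[B]^{K-J}$ with $|L_v|>C_0\,B^{K/2-J}\deg(v)$.
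\item[Output:] A proper coloring in which every node $v$ has a color from $L_v$.
\end{description}
The algorithm takes $O(B^t)$ rounds and uses messages of $O(\log B)$ bits. All constants depend only on $K$.
\end{theorem}

If $K=2J$ and $B^J=\Theta(\Delta)$, the theorem gives $O(\Delta)$ colors in $O(\Delta^{t/J})$ rounds. The triple $(1,2,4)$ recovers the exponent $1/2$. The triples $(2,5,10)$ and $(3,9,18)$ give $2/5$ and $1/3$. Larger triples lead to the next result. In \emph{$(\deg+1)$-list coloring}, each node $v$ must take its color from a given list of more than $\deg(v)$ colors.

\begin{theorem}\label{thm:list}
For every constant $\eps>0$, $(\deg+1)$-list coloring with colors from $[C]$ can be solved deterministically in $O(\Delta^{1-1/\sqrt2+\eps}\log C+\log^* n)$ \LOCAL{} rounds. The same holds in \CONGEST{} if $C\le\poly n$.
\end{theorem}

\begin{corollary}\label{cor:k}
There are deterministic \CONGEST{} algorithms that compute
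\begin{enumerate}
\item a $(\Delta+1)$-coloring in $O(\Delta^{0.293}+\log^* n)$ rounds;
\item an $O(k\Delta)$-coloring in $O((\Delta/k)^{0.293}+\log^* n)$ rounds, for any $1\le k\le\Delta$.
\end{enumerate}
\end{corollary}

For polynomially large $k$ we can do better. For $0<\alpha\le1$ put
\[
\tau(\alpha)=1-\sqrt{1-\alpha^2/2},\qquad\text{so that}\qquad \alpha^2/4\le\tau(\alpha)\le(1-1/\sqrt2)\,\alpha^2 .
\]

\begin{theorem}\label{thm:trade}
For all constants $0<\alpha\le1$ and $\eps>0$, a deterministic \CONGEST{} algorithm computes an $O(\Delta^{2-\alpha})$-coloring in $O(\Delta^{\tau(\alpha)+\eps}+\log^* n)$ rounds.
\end{theorem}

The exponent in \cite{Mau21} is $\alpha/2$. For $O(\Delta^{3/2})$ colors, for example, it drops from $0.25$ to $0.065$.

\paragraph{Ruling sets.}
A \emph{$(2,r)$-ruling set} is an independent set that has a member within distance $r$ of every node.

\begin{theorem}\label{thm:ruling}
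A $(2,3)$-ruling set can be computed deterministically in $O(\Delta^{1/3}+\log^* n)$ \CONGEST{} rounds. For constants $r\ge4$ and $\eps>0$, a $(2,r)$-ruling set can be computed in $O(\Delta^{\sigma+\eps}+\log^* n)$ rounds, where $\sigma=2/(r+1+\sqrt{2r-1})$.
\end{theorem}

The exponent in \cite{Mau21} is $2/(r+2)$. For $r=3$ our bound matches the $\Omega(\Delta^{1/r})$ lower bound of \cite{BBKO22}.

\paragraph{Lower bounds for color reduction.}
Maus \cite{Mau21} points out that even a two-round reduction from $O(\Delta^2)$ to $\Delta+1$ colors had not been ruled out. We prove a bound for any number of rounds, with unique IDs.

\begin{theorem}\label{thm:lower}
There is a constant $C_1$ such that the following holds for all integers $\Delta\ge2$, $T\ge1$, $\Delta<c\le\Delta^2$ and $n\ge\Delta^{C_1T}$. If a deterministic $T$-round \LOCAL{} algorithm $c$-colors every forest of maximum degree at most $\Delta$ whose nodes have the IDs $1,\dots,n$, then
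\[
c\ \ge\ \frac{\Delta^{1+1/(T+1)}}{C_1\,T^4\log\Delta}.
\]
\end{theorem}

So coloring with $\Delta+1$ colors, or even with $\Delta\poly\log\Delta$ colors, takes
\[
\Omega\big(\min\{\log\Delta/\log\log\Delta,\ \log_\Delta n\}\big)
\]
deterministic rounds. Taking $n=\Delta^{\Theta(\log\Delta)}$ gives the bound on $f$ stated above. Taking $\log\Delta=\sqrt{\log n\log\log n}$ gives $\Omega(\sqrt{\log n/\log\log n})$ rounds as a function of $n$.

\subsection{Related Work}

For $(\Delta+1)$-coloring, $f=O(\Delta)$ was reached in \cite{BE09,Kuh09}. Barenboim \cite{Bar16} gave the first sublinear bound, and Fraigniaud, Heinrich and Kosowski \cite{FHK16} reached $\sqrt\Delta\poly\log\Delta$. The logarithmic factors were reduced in \cite{BEG18,MT20}, the bound was carried over to \CONGEST{} in \cite{FK23,FK26a}, and the factors were removed in \cite{FK26b}. For lists, \cite{FK26b} obtains $f=O(\sqrt\Delta\log(1+C/\Delta))$, which Theorem~\ref{thm:list} improves for every $C$. As a function of $n$, the best deterministic bound is $\tilde O(\log^{5/3}n)$ \cite{GG24}.

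Our algorithm uses several known ideas. Greedy sweeps through the classes of an auxiliary coloring appear in \cite{BE09,FK26a}. Choosing a translate of a polynomial curve and then a point on it is Barenboim's refinement \cite{Bar16} of Linial's color reduction. Colors are fixed piece by piece in \cite{Kuh20}, and with a potential function in \cite{BKM20,GK21}. Those potentials bound the conflicts in the whole graph, whereas ours bounds them at each node. The step from Theorem~\ref{thm:main} to Theorem~\ref{thm:list} is degree halving \cite{FHK16} combined with the hashing argument of \cite{FK26b}. The new ingredient is the family of overlapping schedules.

Lower bounds were known for one-round algorithms \cite{SV93,KW06,HKMS16,Mau21}. Hefetz, Kuhn, Maus and Steger \cite{HKMS16} also proved an $\Omega(\Delta^{1/3})$ bound for $O(\Delta)$-coloring in a weaker model, in which a node cannot tell how many neighbors sent the same message. Our algorithm counts neighbors, and it shows that their bound does not extend to \LOCAL. Our lower bound is a round elimination argument \cite{Bra19} on an ID graph \cite{BCG21,BGR21}. One of its invariants is a fractional form of the $\Delta$-coloring fixed point of Balliu, Brandt, Kuhn and Olivetti \cite{BBKO22}.

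\subsection{Roadmap}

Section~\ref{sec:alg} proves Theorem~\ref{thm:main}, and Section~\ref{sec:app} derives the other upper bounds from it. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read on its own. Section~\ref{sec:conc} lists open questions.

\section{Main Algorithm: Coloring Digit by Digit}\label{sec:alg}

We first record which parameters are available.

\begin{lemma}\label{lem:param}
For all $0<\alpha\le1$ and $\eps>0$ there is an admissible triple $(t,J,2M)$ with $J=\lceil\alpha M\rceil$ and $t/M\le\tau(\alpha)+\eps$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(\alpha)$. Then $2\tau(2-\tau)=\alpha^2$ and $\tau<\alpha/2$. Fix $\tau'$ with $\tau<\tau'<\min\{\tau+\eps,\alpha/2\}$ and let $t=\lceil\tau'M\rceil$. As $M\to\infty$, we have $J(J+1)/M^2\to\alpha^2$ and $2t(2M-t)/M^2\to2\tau'(2-\tau')>\alpha^2$. So every large $M$ works.
\end{proof}

Now fix an admissible $(t,J,K)$ and a base $B$. Let $\lambda_0(v)$ be the input color of $v$. The nodes choose digits $\lambda_1(v),\dots,\lambda_K(v)\in[B]$ in this order. The first $J$ digits are the priority, and the last $K-J$ are the output color.

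Suppose the digits up to $\lambda_i$ have been chosen. The \emph{type} $s_i(u,v)$ of an edge $uv$ is the largest $s\le i$ with $\lambda_s(u)\ne\lambda_s(v)$. It exists because $\lambda_0$ is proper. We write $u\prec_iv$ if $\lambda_s(u)<\lambda_s(v)$ for this $s$. In that case $v$ is responsible for the edge. The output is proper exactly if every edge has type greater than $J$ at the end.

The plan is as follows. Consider the edges of type $s$ for which $v$ is responsible. Each new digit separates all but an $O(B^{-1/2})$ fraction of them without any waiting. If the new digit is chosen in the order of $\lambda_s$, which multiplies the time by $B$, only a $B^{-1}$ fraction survives. There are $K-s$ digits after $\lambda_s$. If $s$ of them wait for $\lambda_s$, the surviving fraction is $O(B^{-K/2})$, whatever the value of $s$.

The next lemma provides one digit with these guarantees for all types at once. We write $\avg\kappa$ for the average value of a function $\kappa$, and we set $f=2K\cdot2^K$ and $\gamma=f^{2^K}$.

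\begin{lemma}\label{lem:select}
Let $1\le i\le K$ and $S\subseteq[i-1]$. Suppose all nodes know the values $\lambda_0,\dots,\lambda_{i-1}$ of their neighbors, and write $\prec$ for $\prec_{i-1}$. Let each node $v$ have a cost function $\kappa_v:[B]\to\mathbb R$ and a weight $w_v(u)\ge0$ for each neighbor $u\prec v$. In $3^iB^{|S|}$ rounds with $O(\log B)$-bit messages, the nodes can choose and announce values $x_v\in[B]$ such that for every $v$,
\begin{equation}\label{eq:select}
\kappa_v(x_v)+\sum_{u\prec v}w_v(u)\,\one[x_u=x_v]\ \le\ \avg\kappa_v+\sum_{u\prec v}w_v(u)\,g\big(s_{i-1}(u,v)\big).
\end{equation}
Here $g(s)=1/B$ for $s\in S$, and $g(s)=\gamma/\sqrt B$ for $s\notin S$.
\end{lemma}

\begin{proof}
By induction on $j=0,\dots,i$ we construct a procedure $\Sel_j(Q)$ for each alphabet size $Q=B^{2^{-h}}$ with integer $0\le h\le K-j$. Any set $W$ of nodes can run it, with arbitrary costs on $[Q]$ and arbitrary nonnegative weights. It chooses and announces values in $[Q]$ that satisfy \eqref{eq:select} with two changes. The sums range only over neighbors in $W$ of type less than $j$, and $g$ is replaced by
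\[
g_{j,Q}(s)=\begin{cases}1/Q&\text{if }s\in S,\\ f^{2^j}/\sqrt Q&\text{otherwise.}\end{cases}
\]
The lemma then follows by running $\Sel_i(B)$ on all nodes.

In $\Sel_0(Q)$ each node picks a minimizer of its cost and announces it. To define $\Sel_{j+1}(Q)$, consider the neighbors $u\prec v$ in $W$. Let $N_=$ contain those of type $j$, and $N_<$ those of smaller type.

\textbf{Case $j\in S$: wait.} Run $B$ phases. In phase $a$, the nodes of $W$ with $\lambda_j=a$ run $\Sel_j(Q)$ with their given weights and the costs
\[
x\mapsto\kappa_v(x)+\sum_{u\in N_=}w_v(u)\one[x_u=x].
\]
The nodes of $N_=$ have chosen in earlier phases, so $v$ knows this function. Its average is $\avg\kappa_v+\sum_{N_=}w_v(u)/Q$. The nodes of $N_<$ run in the same phase as $v$, so the induction hypothesis gives the claim.

\textbf{Case $j\notin S$: use curves.} Let $q=\sqrt Q$. This is a power of two and $q\ge B^{2^{-K}}$, so $q^f\ge B^{2K}$. We can therefore assign to the possible values of $\lambda_j$ distinct polynomials over $\mathbb F_q$ with degree at most $f$ and constant term zero. Let $P_v$ be the polynomial of $v$, and identify $[Q]$ with $\mathbb F_q^2$. The nodes run $\Sel_j(q)$ twice.
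\begin{enumerate}
\item Node $v$ chooses $y_v\in\mathbb F_q$. It gives $u\in N_<$ the weight $w_v(u)g_u$, where $g_u=g_{j,q}(s_{i-1}(u,v))$, and uses the cost $\kappa'(y)=\frac1q\sum_z\kappa_v(z,P_v(z)+y)$.
\item Node $v$ chooses $z_v\in\mathbb F_q$. It gives $u\in N_<$ the weight $w_v(u)\one[y_u=y_v]$, and uses the cost
\[
\kappa''(z)=\kappa_v(z,P_v(z)+y_v)+\sum_{u\in N_=}w_v(u)\,\one[P_u(z)+y_u=P_v(z)+y_v].
\]
\end{enumerate}
Then $v$ announces $x_v=(z_v,P_v(z_v)+y_v)$.

For $u\in N_<$ we have $P_u=P_v$, so $x_u=x_v$ exactly if $y_u=y_v$ and $z_u=z_v$. For $u\in N_=$, the equality $x_u=x_v$ makes the indicator in $\kappa''(z_v)$ equal to one. This indicator equals one for at most $f$ values of $z$, because $P_u-P_v$ is a nonconstant polynomial of degree at most $f$. We apply the induction hypothesis to the second call and then to the first, and use $\avg\kappa'=\avg\kappa_v$. The left side of \eqref{eq:select} is at most
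\begin{align*}
\kappa''(z_v)+\sum_{N_<}w_v(u)\one[y_u=y_v]\one[z_u=z_v]
&\le\kappa'(y_v)+\frac fq\sum_{N_=}w_v(u)+\sum_{N_<}w_v(u)g_u\one[y_u=y_v]\\
&\le\avg\kappa_v+\frac fq\sum_{N_=}w_v(u)+\sum_{N_<}w_v(u)g_u^2 .
\end{align*}
The claim follows since $g_{j,q}(s)^2=g_{j+1,Q}(s)$ and $f/q\le g_{j+1,Q}(j)$.

\textbf{Rounds and messages.} $\Sel_0$ takes one round. The first case multiplies the number of rounds by $B$, and the second by at most $3$. Only chosen symbols are sent. Costs and weights stay private.
\end{proof}

It remains to decide which digits wait for which.

\begin{lemma}\label{lem:sched}
There are sets $S_1,\dots,S_K$ with $S_i\subseteq[\min\{i-1,J\}]$ and $|S_i|\le t$ such that every $s\in[J]$ lies in at least $s$ of them.
\end{lemma}

\begin{proof}
For $i\le J$ let $S_i=\{s\ge1: i-t\le s<i\}$. Each $s\in[J]$ lies in $\min\{t,J-s\}$ of these sets. It therefore needs $r_s$ more, where $r_s=0$ for $s\le t$, $r_s=s-t$ for $t<s\le J-t$, and $r_s=2s-J$ for $s>J-t$. Admissibility gives $r_s\le J\le K-J$ and
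\[
\sum_sr_s=\frac{(J-2t)(J-2t+1)}2+t(J-t+1)=\frac{J(J+1)}2-tJ+t^2\le t(K-J).
\]
Write down $r_1$ copies of $1$, then $r_2$ copies of $2$, and so on. Deal this sequence cyclically to $S_{J+1},\dots,S_K$. Copies of the same number land in different sets, and no set receives more than $t$ numbers.
\end{proof}

Let $g_i$ be the function $g$ of Lemma~\ref{lem:select} for $S=S_i$. For $0\le s\le i\le K$ define
\[
\omega_i(s)=\prod_{l=i+1}^Kg_l(s)\quad\text{if }s\le J,\qquad\qquad\omega_i(s)=0\quad\text{if }s>J.
\]
For $0\le s\le J$, at least $s$ of the $K-s$ factors of $\omega_s(s)$ equal $1/B$. Hence
\begin{equation}\label{eq:delta}
\omega_s(s)\le\delta:=\gamma^KB^{-K/2}.
\end{equation}
Let $\pi_i(v)$ be the probability that the color of $v$ lies outside $L_v$ if its digits after $\lambda_i$ are filled in uniformly at random.

\begin{framed}
\noindent\textbf{Algorithm 1} (at node $v$). Send $\lambda_0(v)$ to all neighbors.

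\noindent For $i=1,\dots,K$, choose $\lambda_i(v)$ by Lemma~\ref{lem:select} with
\begin{itemize}
\item the set $S=S_i$,
\item the weights $w_v(u)=\omega_i(s_{i-1}(u,v))$,
\item the cost $\kappa_v(x)$ equal to the value of $\pi_i(v)$ when $\lambda_i(v)=x$.
\end{itemize}
\noindent Output $(\lambda_{J+1}(v),\dots,\lambda_K(v))$.
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds on rounds and messages follow from Lemmas~\ref{lem:select} and~\ref{lem:sched}. For correctness let $C_0=(J+1)\gamma^K$, fix a node $v$, and consider
\[
\Phi_i=\pi_i(v)+\sum_{u\prec_iv}\omega_i\big(s_i(u,v)\big).
\]
By \eqref{eq:delta}, $\Phi_0\le1-|L_v|/B^{K-J}+\delta\deg(v)$.

\textbf{One digit.} A neighbor $u$ with $\lambda_i(u)=\lambda_i(v)$ keeps its type and its order relative to $v$. We have $\avg\kappa_v=\pi_{i-1}(v)$ and $g_i(s)\omega_i(s)=\omega_{i-1}(s)$. So by \eqref{eq:select}, these neighbors and the term $\pi_i(v)$ together contribute at most $\Phi_{i-1}$ to $\Phi_i$. Every other neighbor gets type $i$. It contributes at most $\delta$ if $i\le J$, and nothing if $i>J$.

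\textbf{The output.} Summing over all digits gives
\[
\Phi_K\le1-|L_v|/B^{K-J}+(J+1)\delta\deg(v)<1,
\]
by the assumption on $|L_v|$. Every term of $\Phi_K$ is $0$ or $1$, so all terms are $0$. Thus the color of $v$ lies in $L_v$, and every neighbor $u\prec_Kv$ has type greater than $J$. Each edge has a responsible endpoint, so the coloring is proper.
\end{proof}

\begin{remark}\label{rem:tight}
The condition $J(J+1)\le2t(K-t)$ is necessary in Lemma~\ref{lem:sched}. The numbers $s>t$ need $J(J+1)/2-t(t+1)/2$ places. The set $S_i$ offers them at most $\min\{t,\max\{0,i-1-t\}\}$ places, which sums to $t(K-2t)+t(t-1)/2$. So other sets $S_i$ in that lemma cannot improve the exponent $\tau(\alpha)$.
\end{remark}

\section{Applications}\label{sec:app}

Every algorithm below starts by computing an $m$-coloring with $m=O(\Delta^2)$ in $O(\log^* n)$ rounds \cite{Lin92}. A coloring is \emph{$d$-defective} if each node has at most $d$ neighbors of its own color.

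\begin{lemma}[\cite{Kuh09}]\label{lem:def}
Given a proper $m$-coloring and an integer $0\le d\le\Delta$, a $d$-defective $O((\Delta/(d+1))^2)$-coloring can be computed deterministically in $O(\log^* m)$ \CONGEST{} rounds.
\end{lemma}

\subsection{Faster $(\Delta+1)$-Coloring}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Apply Lemma~\ref{lem:param} with $\alpha=1$ and $\eps/2$, so that $K=2J$. Let $B$ be the smallest base with $B^J\ge16\Delta$ and $B^{2K}\ge m$. Then $B=O(\Delta^{1/J})$. Theorem~\ref{thm:main} handles lists in $[B]^J$ of size greater than $C_0\deg(v)$.

A color of a node's list is \emph{available} if no neighbor has taken it. An uncolored node always has more available colors than uncolored neighbors. We run one phase for each power of two $\ell\le\Delta$, in decreasing order. The phase reduces the maximum degree of the uncolored subgraph from at most $2\ell$ to less than $\ell$. After the last phase, the remaining nodes take any available color.

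\textbf{Hashing, as in \cite{FK26b}.} Let $r=\lceil\log_2C\rceil+1$. There are maps $h_1,\dots,h_r:[C]\to[B]^J$ such that every set of $\ell$ colors has at least $\ell/2$ images under one of them. To see this, reveal the images of a fixed $\ell$-set under a random map one by one. Each repeats an earlier image with probability at most $1/16$. So the map fails with probability at most $2^\ell16^{-\ell/2}=2^{-\ell}$. All $r$ maps fail with probability less than $C^{-\ell}$, and a union bound over the sets applies. All nodes find the same maps by local exhaustive search.

\textbf{One phase.} Let $d=\lfloor\ell/(4C_0)\rfloor$. By Lemma~\ref{lem:def}, compute a $d$-defective coloring of the uncolored subgraph with $O(1)$ classes. Go through all pairs of a class and a map $h_j$. An uncolored node of the class takes part if its available colors have at least $\ell/2$ images under $h_j$. Since $\ell/2>C_0d$, these nodes can run Theorem~\ref{thm:main} on the subgraph they induce, with the images as lists. Each then takes and announces an available preimage of its result. The coloring stays proper.

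Suppose $v$ ends the phase uncolored and with at least $\ell$ uncolored neighbors. Then it has $\ell$ available colors, and they have at least $\ell/2$ images under some $h_j$. These colors were available throughout the phase. So $v$ took part when its class was paired with $h_j$, a contradiction.

All phases together take $O(\log\Delta\cdot(\log^*\Delta+B^t\log C))$ rounds, and $B^t=O(\Delta^{\tau(1)+\eps/2})$.
\end{proof}

\subsection{Improved Trade-offs}

\begin{proof}[Proof of Corollary~\ref{cor:k}]
Part 1 is Theorem~\ref{thm:list} with $C=\Delta+1$, since $1-1/\sqrt2<0.293$. For part 2 we split the graph as in \cite{Mau21}. Lemma~\ref{lem:def} with $d=\lfloor\Delta/k\rfloor$ gives $O(k^2)$ classes of maximum degree at most $d$. Apply part 1 to all classes in parallel, with disjoint palettes of $d+1$ colors. This uses $O(k\Delta)$ colors in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trade}]
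Take $(t,J,K)$ with $K=2M$ from Lemma~\ref{lem:param}. Let $B$ be the smallest base with $B^M>C_0\Delta$ and $B^{2K}\ge m$, so $B=O(\Delta^{1/M})$. The full lists $L_v=[B]^{K-J}$ satisfy the hypothesis of Theorem~\ref{thm:main}. We obtain $B^{2M-J}=O(\Delta^{2-\alpha})$ colors in $O(\Delta^{t/M})$ rounds.
\end{proof}

\subsection{Ruling Sets}

\begin{lemma}[\cite{SEW13,KMW18}]\label{lem:rul}
For constant $r$, a $c$-coloring can be turned into a $(2,r)$-ruling set deterministically in $O(c^{1/r})$ \CONGEST{} rounds.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ruling}]
For $r=3$, apply Lemma~\ref{lem:rul} to the $(\Delta+1)$-coloring of Corollary~\ref{cor:k}. For $r\ge4$, the number $\alpha=2-r\sigma$ lies in $(0,1]$. Since $(r^2+2)\sigma^2-4(r+1)\sigma+4=0$, we have $\alpha^2=2\sigma(2-\sigma)$, that is, $\tau(\alpha)=\sigma$. Theorem~\ref{thm:trade} gives $O(\Delta^{r\sigma})$ colors in $O(\Delta^{\sigma+\eps}+\log^* n)$ rounds, and Lemma~\ref{lem:rul} adds $O(\Delta^\sigma)$ rounds.
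\end{proof}

\section{Multi-Round Color Reduction}\label{sec:lower}

This section proves Theorem~\ref{thm:lower}. We may assume $T\le\log_2\Delta$, since otherwise $c>\Delta$ already implies the claim. Fix a $T$-round algorithm as in the theorem, and set
\[
\Lambda=\ln\big(c(T+1)+2\big),\quad d=2T^2\Lambda,\quad\Gamma=\frac{1000\,T^2dc}\Delta,\quad\beta=e^{-1/T},\quad\xi=\frac1{400\,T^2c^2}.
\]
We will show that $\Gamma^{T+1}\ge\Delta$.

We remove the rounds one at a time. A node that can no longer determine its color keeps a weight on each color and pays a small cost on each edge. Initially one color has weight $1$. When no rounds are left, most nodes must have only tiny weights. So at some step a weight falls by a factor of at least $\Gamma$. From then on, neighbors whose weights fell at the same step pay $\Gamma$ times the inner product of these weights. Without communication, they cannot afford this.

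\subsection{IDs and Views}

\begin{lemma}\label{lem:id}
There are $N\le\Delta^{O(T)}$, $\rho>0$, and edge-disjoint graphs $H_1,\dots,H_\Delta$ on $[N]$ whose union has no cycle of length at most $2T+3$, such that for all $i$ and all $y\in[0,1]^N$,
\begin{equation}\label{eq:mix}
\Big|\sum_{uv\in H_i}y_uy_v-\rho\Big(\sum_uy_u\Big)^2\Big|\le\xi\rho N^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $D=\lceil576/\xi^2\rceil$, $N=4(D\Delta)^{2T+3}$ and $\rho=D/(4N)$. Take $2N$ vertices. Independently for each pair, put it into at most one graph $H_i$, choosing each with probability $2\rho$. The number of $H_i$-edges inside a fixed set is binomial with mean at most $DN$. By Bernstein's inequality, it differs from its mean by more than $\xi DN/8=\xi\rho N^2/2$ with probability at most $2\exp(-\xi^2DN/192)\le2e^{-3N}$. So with probability above $1/2$, this happens for no set and no $i$. The expected number of cycles of length at most $2T+3$ is at most $N/4$, so with probability at least $3/4$ there are at most $N$ of them.

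Fix an outcome with both properties, and delete $N$ vertices that meet all short cycles. The function $\sum_{uv\in H_i}y_uy_v-2\rho\sum_{u<v}y_uy_v$ is multilinear. Its extreme values on $[0,1]^N$ are thus attained at $0/1$ vectors, where its absolute value is at most $\xi\rho N^2/2$. Finally, $\rho\sum_uy_u^2\le\rho N\le\xi\rho N^2/2$.
\end{proof}

Choose $C_1$ so large that $n\ge N$. A \emph{legal tree} is a possibly infinite tree with IDs from $[N]$ on its nodes and \emph{classes} from $[\Delta]$ on its edges, subject to two rules. An edge of class $i$ joins IDs that are adjacent in $H_i$. A node has exactly one edge of class $i$ if its ID is not isolated in $H_i$. Ports are numbered in the order of the classes. The \emph{$R$-view} of a node is the labeled subtree within distance $R$ of it. It also determines the degrees and port numbers of its nodes.

Paths in a legal tree map to non-backtracking walks in $\bigcup_iH_i$. So the nodes within distance $T+1$ of the endpoints of an edge have distinct IDs. Adding isolated nodes turns this subtree into a valid input. Hence the algorithm maps $T$-views to colors and properly colors every legal tree.

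A \emph{$j$-profile} is a tuple $p=(p^0,\dots,p^j)$ of vectors in $\mathbb R_{\ge0}^c$ whose entries sum to $\beta^j$ in total, and in which all entries of $p^1,\dots,p^j$ are at most $1/\Gamma$. The $j$-profiles form a polytope $\mathcal P_j$. A \emph{$j$-solution} assigns to each $(T-j)$-view of a node $v$ a profile $p_v\in\mathcal P_j$ and costs $w_{v,1},\dots,w_{v,\Delta}\ge0$. In every legal tree it must satisfy the following conditions.
\begin{enumerate}
\item[(a)] For every node $v$, we have $\sum_iw_{v,i}\le2jT\Lambda$, and every nonzero entry of $p_v^0$ is at least $\Gamma^{-j}$.
\item[(b)] For every edge $uv$ of class $i$ and every color $x$, we have $w_{u,i}\ge p_u^0(x)$ or $w_{v,i}\ge p_v^0(x)$.
\item[(c)] For every edge $uv$ of class $i$ and every $s\in[j]$, we have $w_{u,i}+w_{v,i}\ge\Gamma\langle p_u^s,p_v^s\rangle$.
\end{enumerate}
The algorithm gives a $0$-solution: let $p_v^0$ be the indicator vector of the output color, and let all costs be zero.

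\subsection{Eliminating One Round}

Call an affine function $p\mapsto\langle a,p\rangle-r$ \emph{tame} if $r$ and all entries of $a$ lie in $[0,1]$. The next lemma lets a node fix its profile before it hears from its neighbors.

\begin{lemma}\label{lem:minimax}
Let $j\le T$ and $d'\ge0$, and let $\mathcal F_1,\dots,\mathcal F_\Delta$ be finite nonempty sets of tame functions. Suppose that for every choice of $F_i\in\mathcal F_i$, $i\in[\Delta]$, some $p\in\mathcal P_j$ has $\sum_iF_i(p)\le d'$. Then some $p^*\in\mathcal P_j$ has
\[
\sum_i\max_{F\in\mathcal F_i}F(\beta p^*)\le d'+2T\Lambda .
\]
\end{lemma}

\begin{proof}
Draw the functions $F_i=\langle a_i,\cdot\rangle-r_i$ independently from arbitrary distributions on the sets $\mathcal F_i$. Let $\bar a=\mathbb E\sum_ia_i$, $\bar r=\mathbb E\sum_ir_i$ and $\eta=1/T$. A random variable $X\in[0,1]$ satisfies $\mathbb Ee^{\theta X}\le\exp((e^\theta-1)\mathbb EX)$ for every real $\theta$. By Markov's inequality, each of the bounds
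\[
\eta\sum_ia_i(\nu)\ge(1-e^{-\eta})\,\bar a(\nu)-\Lambda\quad\text{(one for each coordinate $\nu$)},\qquad\eta\sum_ir_i\le(e^\eta-1)\,\bar r+\Lambda
\]
fails with probability at most $e^{-\Lambda}$. There are at most $c(T+1)+1<e^\Lambda$ of them, so some outcome satisfies them all. Let $p$ be the profile that the hypothesis provides for this outcome. Its entries sum to at most $1$, and $1-e^{-\eta}=\beta(e^\eta-1)$. Hence
\[
\eta d'\ge\eta\sum_iF_i(p)\ge(e^\eta-1)\big(\beta\langle\bar a,p\rangle-\bar r\big)-2\Lambda .
\]
As $e^\eta-1\ge\eta$, this gives $\mathbb E\sum_iF_i(\beta p)\le d'+2T\Lambda$.

So for all distributions some $p$ achieves this bound. The expectation is affine in $p$ and affine in the tuple of distributions, and both range over polytopes. By the minimax theorem, a single $p^*$ achieves the bound for all distributions.
\end{proof}

\begin{lemma}\label{lem:elim}
If $j<T$ and there is a $j$-solution, then there is a $(j+1)$-solution.
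\end{lemma}

\begin{proof}
Let $R=T-j$. The \emph{view of an edge} $uv$ is the union of the $(R-1)$-views of $u$ and $v$. The ID of a node is constrained only by its neighbors, so legal trees have two product properties.
\begin{itemize}
\item Given the view of $uv$, any extension to an $R$-view of $u$ can be combined with any extension to an $R$-view of $v$.
\item Given the $(R-1)$-view of $v$, the views of its edges can be chosen independently, and together they form an $R$-view of $v$.
\end{itemize}

\textbf{Step 1: a cost function for each endpoint of an edge.}
Fix a view $e$ of an edge $uv$ of class $i$, where $u$ has the smaller ID. Let $A_v$ be the finite set of pairs $(p_v,w_{v,i})$ that arise from its extensions, and define $A_u$ likewise. By the first property, (b) and (c) hold for any member of $A_u$ together with any member of $A_v$.

Let $X_v$ be the set of colors $x$ such that $w\ge p^0(x)$ for all $(p,w)\in A_v$, and define $X_u$ likewise. By (b), $X_u\cup X_v=[c]$. Let $Z=[0,1/\Gamma]^c$, and for $s\in[j]$ define
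\[
W_u^s(z)=\max\Big\{0,\max_{(p,w)\in A_v}\big(\Gamma\langle z,p^s\rangle-w\big)\Big\},\qquad
W_v^s(z')=\max_{z\in Z}\big(\Gamma\langle z,z'\rangle-W_u^s(z)\big).
\]
The second definition gives
\begin{equation}\label{eq:dual}
W_u^s(z)+W_v^s(z')\ge\Gamma\langle z,z'\rangle\qquad\text{for all }z,z'\in Z.
\end{equation}
By (c), $W_u^s(p^s)\le w$ for all $(p,w)\in A_u$. By the first definition, $W_v^s(p^s)\le w$ for all $(p,w)\in A_v$. Now put
\[
F_{e,v}(p)=\max\Big\{0,\ \max_{x\in X_v}p^0(x),\ \Gamma^{-j}\sum_{x\in X_v}p^0(x),\ \max_{s\in[j]}W_v^s(p^s)\Big\},
\]
omitting empty maxima, and define $F_{e,u}$ in the same way. We claim that
\begin{equation}\label{eq:dom}
F_{e,v}(p)\le w\qquad\text{for all }(p,w)\in A_v,
\end{equation}
and likewise for $u$. Only the third term remains to be checked. If it is nonzero, then (a) gives some $x\in X_v$ with $w\ge p^0(x)\ge\Gamma^{-j}$. The term itself is at most $\Gamma^{-j}$.

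On nonnegative vectors with entry sum at most $1$, both $F_{e,u}$ and $F_{e,v}$ are maxima of finitely many tame functions, including the zero function. We call these their \emph{pieces}. Indeed, the maximum over $z\in Z$ may be restricted to the vertices of the finitely many polytopes on which $W_u^s$ is affine. All linear coefficients lie in $[0,1]$, and all offsets $r$ are nonnegative. A function with $r>1$ is negative on these vectors and can be discarded.

\textbf{Step 2: a profile for each node.}
Fix an $(R-1)$-view of a node $v$. Let $\mathcal F_i$ consist of the pieces of $F_{e,v}$, over all views $e$ of the class-$i$ edge of $v$ that extend this view. If $v$ has no such edge, let $\mathcal F_i=\{0\}$. Any choice of $F_i\in\mathcal F_i$ comes from edge views that together form an $R$-view of $v$. By \eqref{eq:dom} and (a), the profile $p$ of that view satisfies $\sum_iF_i(p)\le2jT\Lambda$.

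Lemma~\ref{lem:minimax} now provides a profile $p^*$. Put $\hat p_v=\beta p^*$ and define the new costs by $w_{v,i}=\max_{F\in\mathcal F_i}F(\hat p_v)$. They are nonnegative and sum to at most $2(j+1)T\Lambda$. To obtain the new profile $p_v$ from $\hat p_v$, move every entry of $\hat p_v^0$ that is less than $\Gamma^{-j-1}$ into a new vector $p_v^{j+1}$. Then $p_v\in\mathcal P_{j+1}$, and (a) holds.

\textbf{Step 3: the edge conditions.}
Consider an edge $uv$ of class $i$ with view $e$ in a legal tree. The new costs satisfy $w_{u,i}\ge F_{e,u}(\hat p_u)$ and $w_{v,i}\ge F_{e,v}(\hat p_v)$. Condition (b) follows from $X_u\cup X_v=[c]$. Condition (c) for $s\le j$ follows from \eqref{eq:dual}. For $s=j+1$, the third terms of $F_{e,u}$ and $F_{e,v}$ give
\[
w_{u,i}+w_{v,i}\ge\Gamma^{-j}\sum_{x\in[c]}\min\{p_u^{j+1}(x),p_v^{j+1}(x)\}\ge\Gamma\langle p_u^{j+1},p_v^{j+1}\rangle .
\]
The last step uses that all entries of these two vectors are less than $\Gamma^{-j-1}$.
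\end{proof}

\subsection{No Rounds Left}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:elim} there is a $T$-solution. Its profiles and costs depend only on the ID. Every edge of $H_i$ occurs with class $i$ in some legal tree, so (b) and (c) hold on all edges of $H_i$. By (a), some class $i$ has $\sum_uw_{u,i}\le dN/\Delta$. So the set $U$ of IDs with $w_{u,i}\le2d/\Delta$ has size at least $N/2$.

Suppose that $\Gamma^{-T}>2d/\Delta$. By (a) and (b), for each color $x$ the set $\{u\in U:p_u^0(x)>0\}$ is independent in $H_i$. By \eqref{eq:mix} it has size at most $\sqrt\xi N\le N/(20c)$. Thus $Y=\{u\in U:p_u^0=0\}$ has size at least $N/3$. The entries of each profile sum to $1/e$, so some $s\in[T]$ has
\[
\sum_{u\in Y}\sum_xp_u^s(x)\ge\frac N{9T}.
\]
For each color $x$, apply \eqref{eq:mix} to $y_u=p_u^s(x)\one[u\in Y]$. Summing over $x$ and using the Cauchy--Schwarz inequality, we get
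\[
\sum_{uv\in H_i[Y]}\langle p_u^s,p_v^s\rangle\ge\rho N^2\Big(\frac1{81T^2c}-c\xi\Big)\ge\frac{\rho N^2}{110\,T^2c}.
\]
By \eqref{eq:mix} again, $H_i$ has at most $(1+\xi)\rho N^2$ edges. So some edge $uv$ inside $Y$ has $\langle p_u^s,p_v^s\rangle\ge1/(200T^2c)$. Condition (c) now gives
\[
\frac{4d}\Delta\ge w_{u,i}+w_{v,i}\ge\frac\Gamma{200\,T^2c}=\frac{5d}\Delta,
\]
a contradiction.

Hence $\Delta\le2d\,\Gamma^T\le\Gamma^{T+1}$. Since $\Gamma=2000\,T^4\Lambda c/\Delta$ and $\Lambda=O(\log\Delta)$, the theorem follows.
\end{proof}

\section{Conclusion}\label{sec:conc}

The truly local complexity of $(\Delta+1)$-coloring lies between $\Omega(\log\Delta/\log\log\Delta)$ and $\Delta^{1-1/\sqrt2+o(1)}$. We do not know whether it is polylogarithmic, as it is for edge coloring with $2\Delta-1$ colors. By Remark~\ref{rem:tight}, a smaller exponent needs more than a better choice of the sets in Lemma~\ref{lem:sched}. Our lower bound exploits only a single round in which the weights fall sharply. A superlogarithmic bound would have to add up the small losses of many rounds.

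The gap is also large for constant $T$. Theorem~\ref{thm:lower} shows that about $\Delta^{1+1/(T+1)}$ colors are necessary. It remains open whether $O(\Delta^{2-\alpha})$ colors can be reached in $O(\log^* n)$ rounds for some constant $\alpha>0$.

\end{document}
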